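\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\loss}{\operatorname{loss}}
\newcommand{\ASPT}{\texttt{ASPT}}

\title{Linear-Size Approximate Shortest-Path Trees\\ under Multiple Vertex Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many links of a network must be kept so that a source can still reach every node along an almost shortest path after some nodes have failed? We prove that a linear number is enough, for any fixed number of failures. More precisely, every $n$-vertex undirected graph with non-negative weights has a subgraph of size $(2/\eps)^{\poly(f)}\,n$ that preserves all distances from a given source within a factor of $1+\eps$ after the failure of any $f$ vertices and edges. The bound has no logarithmic factors and does not depend on the weights, and an exponential dependence on $f$ is unavoidable. Stretch $1+\eps$ with near-linear size was previously known only for a single failure, where the size was $O(n\log n/\eps^2)$. For two vertex failures, no subquadratic bound was known for any stretch below $3$. This answers questions of Bil\`o, Gual\`a, Leucci and Proietti. We also obtain vertex-fault-tolerant near-additive spanners of linear size for weighted graphs.
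\end{abstract}

\section{Introduction}

A \emph{shortest-path tree} (SPT) lets a source reach all the nodes of a network as fast as possible with only $n-1$ links, but it survives no failure. A designer who wants both speed and reliability must buy spare links, and would like their number to stay proportional to the size of the tree.

Let $G$ be an undirected graph with $n$ vertices, non-negative edge weights and a source $s$. A spanning subgraph $H$ of $G$ is an \emph{$f$-fault-tolerant $\sigma$-approximate SPT}, or $(f,\sigma)$-\ASPT, if
\[
 d_{H-F}(s,v)\le \sigma\cdot d_{G-F}(s,v)
\]
for every vertex $v$ and every set $F\subseteq V(G)\cup E(G)$ with $|F|\le f$. We call $\sigma$ the \emph{stretch} and $|E(H)|$ the \emph{size}. Stretch $1$ may require $\Omega(n^2)$ edges already for $f=1$ \cite{BGLP14}. We show that, for fixed $f$, any constant stretch above $1$ can be had with $O(n)$ edges.

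\subsection{Related work}

For one edge failure, the swap edges of Nardelli, Proietti and Widmayer \cite{NPW03} give stretch $3$ with size $2n$. For one vertex failure, Baswana and Khanna \cite{BK13} obtained stretch $3$ with size $O(n\log n)$. Our starting point is the work of Bil\`o, Gual\`a, Leucci and Proietti \cite{BGLP14}, who achieved stretch $1+\eps$ with size $O(n\log n/\eps^2)$ for one edge or vertex failure. They asked whether the logarithm can be removed, and what can be done for multiple vertex failures. Baswana, Choudhary, Hussain and Roditty \cite{BCHR18} treated one failure in directed graphs with weights in $[1,W]$. There the size is $\widetilde O(n\log W/\eps)$, and the dependence on $W$ is necessary.

For $f$ \emph{edge} failures, Bil\`o et al.\ \cite{BGLP16} obtained stretch $2f+1$ with size $O(fn)$. They asked whether stretch $1+\eps$ is compatible with size $\widetilde O(n)$ for constant $f>1$. Recently, Das and Gupta \cite{DG26} gave a single-source $(1+\eps)$-approximate oracle for two edge failures that uses $\widetilde O(n\sqrt n)$ space.

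For $f\ge 2$ \emph{vertex} failures in weighted graphs, the best subgraphs we know of are the all-pairs fault-tolerant spanners \cite{CLPR09,DK11,BDPW18,BP19}, with stretch $2k-1$ and size $O(f^{1-1/k}n^{1+1/k})$. They reach linear size only at logarithmic stretch, and give nothing below stretch $3$.

\subsection{Our results}

\begin{theorem}\label{thm:main}
For every integer $f\ge1$ and every $0<\eps\le1$, every $n$-vertex undirected graph with non-negative weights and a source $s$ has an $(f,1+\eps)$-\ASPT{} of size at most $(2/\eps)^{\poly(f)}\,n$. For fixed $f$ and $\eps$, it can be computed in expected polynomial time.
\end{theorem}

This answers, for subgraphs, the three questions of \cite{BGLP14,BGLP16} quoted above. The dependence on $n$ is optimal. Moreover, any stretch below $3$ requires $\Omega(2^fn)$ edges, so for constant $\eps$ the worst-case number of edges per vertex is $2^{f^{\Theta(1)}}$. Section~\ref{sec:spanners} gives this lower bound, together with consequences for sourcewise and near-additive spanners.

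Vertex failures are harder than edge failures because one failed vertex can split a tree into arbitrarily many parts, and a replacement path may visit all of them. Even a small error per part is then too much. Our construction has three stages.
\begin{enumerate}
\item We choose sparser and sparser sets of \emph{terminals} $A_0,A_1,\dots$, and a linear-size subgraph that approximates the light edges of any path staying away from $A_{j+1}$. Such a path can then be bought by paying only for its few heavy edges.
\item From vertices near the terminals of $A_j$ we buy a few paths towards $s$. After the failures, one of them leads either to $A_{j+1}$ or next to a failed element. We show that a failed vertex which blocks such paths in many different places can be guessed in advance from a short list. As a result, every vertex can be routed almost optimally to one of a \emph{constant} number of \emph{centers}.
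\item It follows that every vertex has an almost shortest path to $s$ with only a constant number of missing edges. We remove them one at a time, paying $O(n)$ edges in each round.
\end{enumerate}

\subsection{Other related results}

\paragraph{Unweighted graphs.}
Exact distances from the source can be preserved with $\Theta(n^{3/2})$ edges for one failure \cite{PP13}, with $\Theta(n^{5/3})$ edges for two edge failures \cite{P15}, and with subquadratic size for any fixed number of failures \cite{BGPW17}. For vertex-fault-tolerant spanners with mixed multiplicative and additive stretch, see \cite{BCPS15,PPT26}.

\paragraph{Oracles.}
All-pairs approximate distance oracles are known for multiple edge failures \cite{CCFK17} and for multiple vertex failures \cite{DGR21,L26}. Those with stretch $1+\eps$ take at least quadratic space.

\paragraph{Techniques.}
Our first stage follows the level-by-level pattern of near-additive spanners \cite{EP04,TZ06,EGN19}. Branching on the short segment of a stored path that contains a failure is due to Chechik, Cohen, Fiat and Kaplan \cite{CCFK17}. Subgraphs that miss few edges of each path were studied, without failures, by Kogan and Parter \cite{KP22}. We also use a variant of the fault-tolerant greedy spanner \cite{BDPW18}, random induced subgraphs as in \cite{DK11}, and sampling arguments in the style of \cite{C95,KKT95}. The only results used without proof are Facts~\ref{fact:ftrs} and~\ref{fact:ks}.

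\subsection{Paper organization}

Section~\ref{sec:notation} fixes the notation, and Section~\ref{sec:tools} develops three tools. Sections~\ref{sec:light}, \ref{sec:centers} and~\ref{sec:final} carry out the three stages. Section~\ref{sec:spanners} gives the consequences and the lower bound, and Section~\ref{sec:conclusions} lists open problems.

\section{Notation}\label{sec:notation}

An \emph{element} is a vertex or an edge, and a \emph{fault set} is a set of at most $f$ elements. We write $d^H_F$ for the distance in $H-F$, and $B^H_F(v,r)$ for the set of vertices at distance at most $r$ from $v$ in $H-F$. The superscript is omitted when $H=G$. Distances to failed vertices are infinite. The weight of an edge $e$ is $w(e)$, the length of a path $P$ is $w(P)$, and $P[x,y]$ is the subpath between $x$ and $y$.

We may assume that $G$ is simple, as in \cite{BGLP14}. We also assume that weights are positive and that distinct nontrivial paths have distinct lengths. Adding sufficiently small generic amounts to the weights ensures this. It changes the final stretch by $O(\eps)$, and zero distances are still preserved. It suffices to obtain stretch $1+O(\eps)$ for $\eps\le1/2$.

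To \emph{cut $P$ into $\gamma$-segments} means to partition its vertices greedily into maximal subpaths of length at most $\gamma$. The edges between consecutive segments are the \emph{cut edges}. There are at most $w(P)/\gamma$ of them.

We fix three parameters, in the following order. The first is $\alpha\in(0,1/2]$, with $1/\alpha=\poly(f)$; it is chosen after Lemma~\ref{lem:terminals}. The second is $m=2^{\poly(f)}$, which depends only on $f$ and $\alpha$; it is defined after Lemma~\ref{lem:stops}. The last is $N_0$, from which we define
\[
 M_j=N_j^{\alpha},\qquad N_{j+1}=N_jM_j .
\]
We have $\log M_j=\alpha(1+\alpha)^j\log N_0=\Omega(\alpha^3(j+1)^2\log N_0)$. Hence, for any polynomial $p$, we can take $N_0=(2/\eps)^{\poly(f)}$ so large that
\begin{equation}\label{eq:large}
 M_j\ge\bigl(2^{j+1}\eps^{-1}\log N_{j+1}\bigr)^{p(f)(j+1)}\qquad\text{for all } j\ge0 .
\end{equation}
We assume \eqref{eq:large} for a sufficiently large $p$. In particular, $M_{j+1}\ge4M_j$.

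\begin{fact}[Baswana, Choudhary and Roditty \cite{BCR16}]\label{fact:ftrs}
For every $k$, every digraph with a source has a subgraph of maximum in-degree at most $2^k$ that preserves reachability from the source after the deletion of any set of at most $k$ vertices.
\end{fact}

\begin{fact}[Koml\'os and Szemer\'edi \cite{KS96}; see {\cite[Theorem 2.3]{L24}}]\label{fact:ks}
There is a constant $c>0$ such that, for every $k>0$, every graph of average degree $d$ has a subgraph $\Gamma$ of minimum degree at least $d/4$ in which every vertex set $U$ with $k/2\le|U|\le|V(\Gamma)|/2$ has at least $c|U|/\ln^2(15|U|/k)$ neighbors outside $U$.
\end{fact}

\section{Three tools}\label{sec:tools}

\subsection{Selecting few exits}

Let $K$ be any weighted undirected graph with source $s$. An \emph{exit} is a pair $e=(u,\ell)$ with $u\in V(K)$ and $\ell\ge0$. Its \emph{value} under a fault set $F$ is $\val_F(e)=d^K_F(s,u)+\ell$. We show that any family of exits is represented by a few of its members, for all $F$ at once.

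\begin{lemma}\label{lem:comatching}
Let $0<\delta\le1$. For $1\le i\le h$, let $F_i$ be a fault set and let $P_i$ be a path in $K-F_i$ from $s$ to a vertex $u_i$, with $w(P_i)\le1$. If $d^K_{F_i}(s,u_l)>w(P_l)+\delta$ for all $i\ne l$, then $h\le(2/\delta)^{\poly(f)}$.
\end{lemma}

\begin{proof}
By subdividing edges, we may assume that only vertices fail. Put
\[
 q=f(f+1),\quad \gamma=\frac{\delta}{2q+1},\quad g=\lceil1/\gamma\rceil+1,\quad b=2^{fq}(q+1)(fg)^{q+1}+1,
\]
and suppose that $h\ge2b^2(2b^2g)^f$. Cut each $P_i$ into at most $g$ $\gamma$-segments.

We first confine the failures to a few segments. Start with $I=\{1,\dots,h\}$ and $U=\emptyset$. Suppose that for some $l\in I$ there are at least $|I|/(2b^2)$ indices $i\in I$ such that $F_i$ has a vertex on $P_l$ outside $U$. Then one segment of $P_l$ contains such a vertex for at least $|I|/(2b^2g)$ indices. \emph{Choose} this segment, add its vertices to $U$, restrict $I$ to these indices, and repeat. In each round every remaining $F_i$ gains a vertex in $U$. So the process stops after at most $f$ rounds, with $|I|\ge2b^2$. Now draw $b$ independent uniform indices from $I$. By a union bound, with positive probability they are distinct and satisfy
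\begin{equation}\label{eq:confined}
 F_i\cap V(P_l)\subseteq U\qquad\text{for all drawn } i,l .
\end{equation}

Fix a drawn index $i$. Deleting $F_i$ from each chosen segment leaves at most $q$ subpaths in total, which we call pieces. Follow $P_i$ to its first vertex in $U$, take a piece containing this vertex, and skip to the last vertex of $P_i$ in that piece. Continue to the next vertex in $U$, and so on. No piece is used twice. The parts of $P_i$ that were not skipped are $k+1\le q+1$ possibly trivial subpaths, the \emph{bridges}. They lead from $s$ to a chosen segment $\sigma_1$, from $\sigma_1$ to $\sigma_2$, and so on, and finally from $\sigma_k$ to $u_i$. A bridge has no vertex in $U$ apart from its designated ends on these segments.

The \emph{type} of $i$ consists of $k$, the sequence $\sigma_1,\dots,\sigma_k$, and the lengths of the bridges rounded down to multiples of $\gamma$. There are at most $(q+1)(fg)^{q+1}$ types. Hence a set $I'$ of more than $2^{fq}$ drawn indices have the same type.

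Build a digraph with a source $s^*$, disjoint bidirected copies of $\sigma_1,\dots,\sigma_k$, a vertex $\tau_l$ for each $l\in I'$, and a sink $\tau$. Each bridge of each $l\in I'$ becomes an arc between the copies of its ends, where the first bridge starts at $s^*$ and the last one ends at $\tau_l$. Add all the arcs $(\tau_l,\tau)$. After the deletion of the at most $fq$ copies of vertices of $F_i$, the sink is still reachable through $\tau_i$.

The subgraph of Fact~\ref{fact:ftrs} for $fq$ failures omits some arc $(\tau_i,\tau)$. For this $i$, some $\tau_l$ with $l\ne i$ is therefore also reachable after the deletion. By \eqref{eq:confined}, a path to $\tau_l$ gives a walk from $s$ to $u_l$ in $K-F_i$. It uses one bridge in each position and one subpath of each of $\sigma_1,\dots,\sigma_k$. Its length is at most $w(P_l)+(2k+1)\gamma\le w(P_l)+\delta$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:exits}
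Let $D>0$ and $0<\delta\le1$. From any finite family of exits one can select at most $(2/\delta)^{\poly(f)}$ so that, for every fault set $F$ and every exit $e$ with $\val_F(e)\le D$, some selected exit $e'$ has $\val_F(e')\le\val_F(e)+\delta D$.
\end{lemma}

\begin{proof}
Scale so that $D=1/2$. Say that a family $Y$ \emph{$\gamma$-covers} $e$ if, for every $F$ with $\val_F(e)\le1$, some $e'\in Y$ has $\val_F(e')\le\val_F(e)+\gamma$.

In any family, at most $b=(2/\gamma)^{\poly(f)}$ members are not $\gamma$-covered by the other members. Indeed, each such member $e_i$ has a witness $F_i$. Group these members by $\val_{F_i}(e_i)$, using intervals of width $\gamma/2$. Within a group,
\[
 \val_{F_i}(e_l)>\val_{F_i}(e_i)+\gamma\ge\val_{F_l}(e_l)+\gamma/2\qquad(i\ne l),
\]
so Lemma~\ref{lem:comatching} bounds the size of the group.

Consider a family of $h\ge2$ exits. Set $\gamma=\delta/(8\log_2h)$, and suppose that $h\ge81b^2$. Take a random sample of $a=\lceil\sqrt{hb}\rceil$ members. By symmetry, a further random member fails to be $\gamma$-covered by the sample with probability at most $b/(a+1)$. Keep the sample and the members that it does not cover. For some sample, this leaves at most $3\sqrt{hb}\le h^{3/4}$ exits, and they $\gamma$-cover the whole family.

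Repeat as long as possible. Since $\log_2h$ decreases by a factor of at least $4/3$ each time, the values of $\gamma$ sum to at most $\delta/2=\delta D$. In particular, successive replacements of an exit of value at most $1/2$ have value at most $1$. At the end $h\le(16\delta^{-1}\log_2 2h)^{\poly(f)}$, and hence $h\le(2/\delta)^{\poly(f)}$.
\end{proof}

\subsection{A base spanner and the terminals}

The next subgraph has small stretch around every vertex whose neighborhood is small. Let $t(N)=\lceil C\log_2^3(2N)\rceil$ for a large absolute constant $C$.

\begin{lemma}\label{lem:base}
There is a subgraph $H_0$ of size $O(fn)$ with the following property. Let $F$ be a fault set, $v\notin F$, $r>0$, and $N$ a positive integer. If $|B^{H_0}_F(v,t(N)r)|<N$, then $d^{H_0}_F(v,u)\le t(N)\,d_F(v,u)$ for all $u\in B_F(v,r)$.
\end{lemma}

\begin{proof}
Scan the edges by increasing weight. Reject $e=(x,y)$ if the following holds in the current graph $H_0-F$, for every fault set $F$ avoiding $x,y,e$ and every $N$: either $x$ and $y$ are at most $t(N)$ hops apart, or each of them has at least $N$ vertices within $t(N)$ hops. Otherwise add $e$. (It suffices to test $N\le n+1$.)

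For the stretch, follow a shortest path from $v$ to $u$ in $G-F$. Suppose that the bound holds at a vertex $x$, and that the next edge $(x,y)$ was rejected. The second alternative would put $N$ vertices in $B^{H_0}_F(v,t(N)r)$. So the first one holds, and the bound extends to $y$.

For the size, let $k$ be a large constant times $f$, and suppose that $H_0$ has average degree at least $4(k+f+1)$. Take $\Gamma$ from Fact~\ref{fact:ks}, and let $e=(x,y)$ be its heaviest edge. The expansion bound of Fact~\ref{fact:ks} is increasing in $|U|$, and is at least $2(f+1)$ by the choice of $k$. So at least half of it survives in $\Gamma-e-F$, for any $F$ as above. In this graph $x$ and $y$ each have at least $k$ neighbors. Their balls grow by a factor of $1+\Omega(1/\log^2(2N))$ per hop, until they have at least $N$ or more than $|V(\Gamma)|/2$ vertices. This takes at most $t(N)/2$ hops. If $|V(\Gamma)|\ge2N$, both balls reach $N$ vertices. Otherwise they intersect. Thus $e$ would have been rejected, a contradiction.
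\end{proof}

Put $t_j=t(\lceil N_{j+1}\rceil)$. Put $k_0=N_1$, and $k_j=M_j$ for $j\ge1$. Let $J\ge1$ be the least index with $N_J^{3/4}>n$.

\begin{lemma}\label{lem:terminals}
There are vertex sets $A_0=V(G),A_1,\dots,A_J=\{s\}$, all containing $s$, such that $|A_j\setminus\{s\}|\le n/N_j^{3/4}$ for $j\ge1$ and the following holds. If $F$ is a fault set, $v\notin F$, $j<J$ and $d^{H_0}_F(v,A_{j+1})>t_jr$, then:
\begin{itemize}
\item[(a)] $B_F(v,r)$ has fewer than $N_{j+1}$ vertices, fewer than $k_j$ vertices of $A_j$, and no vertex of $A_{j+1}$;
\item[(b)] $d^{H_0}_F(v,u)\le t_j\,d_F(v,u)$ for all $u\in B_F(v,r)$.
\end{itemize}
\end{lemma}

\begin{proof}
For fixed $v$ and $i$, the set of the $i$ vertices nearest to $v$ in $H_0-F$ takes at most $(2i+1)^f$ values as $F$ varies. To see this, start with $X=\emptyset$ and consider the SPT of $H_0-X$ on the $i$ vertices nearest to $v$. If it avoids $F$, then $X$ and $F$ give the same set. Otherwise add to $X$ a failed element of this tree, which has fewer than $2i$ elements, and repeat.

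Given $A_j$, consider all these sets with $i\le\lceil N_{j+1}\rceil$. There are $nN_{j+1}^{O(f)}$ of them. We want $A_{j+1}$ to meet each one that has at least $N_{j+1}$ vertices or at least $k_j$ vertices of $A_j$. For a suitable $\ell=O(f\log N_{j+1})$, sample each vertex with probability $\ell/N_{j+1}$, and each vertex of $A_j$ also with probability $\ell/k_j$. Then add one vertex from each required set that was missed. The expected number of chosen vertices is
\[
 O(\ell)\left(\frac n{N_{j+1}}+\frac{|A_j|}{k_j}\right)\le\frac{O(\ell)}{M_j^{1/4}}\cdot\frac n{N_{j+1}^{3/4}}\le\frac n{2N_{j+1}^{3/4}},
\]
by \eqref{eq:large}. Fix an outcome of at most twice this size, and add $s$.

Now $B^{H_0}_F(v,t_jr)$ misses $A_{j+1}$. So it has fewer than $N_{j+1}$ vertices, and fewer than $k_j$ vertices of $A_j$. Lemma~\ref{lem:base} gives (b), and shows that this ball contains $B_F(v,r)$. This gives (a).
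\end{proof}

The vertices of $A_j$ are the \emph{terminals of level $j$}. Let $A_j^+=\bigcup_{i\ge j}A_i$, so that $|A_j^+|\le3n/N_j^{3/4}$ for $1\le j<J$. In Sections~\ref{sec:light} and~\ref{sec:centers} we add, for each level $j<J$, at most
\begin{equation}\label{eq:budget}
 |A_j^+|\,(k_jM_j)^{g(f)}
\end{equation}
edges, where the polynomial $g$ does not depend on $\alpha$. We set $\alpha=1/(4g(f))$. Then \eqref{eq:budget} is at most $3n/N_j^{1/4}$ for $j\ge1$, and at most $nN_0^{\poly(f)}$ for $j=0$. Its sum over all levels is $(2/\eps)^{\poly(f)}n$.

\subsection{Anchors}

As $F$ varies, the distance from a terminal to a target set $S$ may take many different orders of magnitude, and we cannot pay for each of them. The next lemma moves us to a nearby vertex $c$, equipped with a set $X\subseteq F$ of failures that already account for its distance from $S$.

\begin{lemma}\label{lem:anchors}
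For any vertex sets $A$ and $S$ there is a family $\mathcal C(A,S)$ of at most $2^{f+1}|A|$ pairs $(c,X)$, called \emph{anchors}, with the following property. For every $S$, every fault set $F$ and every inclusion chain of vertex sets, there is a set $Z$ of at most $f(f+1)^f$ vertices such that, for all $A$ in the chain, $p\in A\setminus F$, $r>0$ and $K\ge1$, one of the following holds:
\begin{itemize}
\item[(i)] $d_F(p,S\cup Z)\le(K+1)^{f+1}r$;
\item[(ii)] some $(c,X)\in\mathcal C(A,S)$ has $X\subseteq F$, $d_F(p,c)\le(K+1)^fr$ and $d_X(c,S)>K\,(d_F(p,c)+r)$.
\end{itemize}
\end{lemma}

\begin{proof}
We define sets $A_X$ for sequences $X$ of at most $f$ distinct vertices, starting with $A_\emptyset=A$. Let $T_X$ be the forest formed by the shortest paths from the vertices of $A_X$ to $S$ in $G-X$, rooted at $S$. If $|X|<f$ and $y$ has at least two children in $T_X$, let $A_{Xy}$ be the set of these children. All other sets are empty. Since $T_X$ has at most $|A_X|$ leaves, $\sum_y|A_{Xy}|\le2|A_X|$. The anchors are the pairs $(c,X)$ with $c\in A_X$, so there are at most $2^{f+1}|A|$.

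For each sequence $X$ of failed vertices, put in $Z$ the child endpoint of each failed edge of $T_X$, and the child of each failed vertex that has exactly one child in $T_X$. Do this for all $A$ in the chain. By induction on $|X|$, the forests $T_X$ of the sets in the chain are nested. So each sequence and each failed element contribute at most one vertex over the whole chain, and $|Z|\le f(f+1)^f$.

Start with $(c,X)=(p,\emptyset)$. While $d_X(c,S)\le K(d_F(p,c)+r)$, follow $T_X$ from $c$ until reaching $S$ or the last vertex before a failed element. Either we are now in $S\cup Z$, or the failed element is a vertex $y$ and we are at some $c'\in A_{Xy}$. In the latter case, continue with $(c',Xy)$. Each move multiplies $d_F(p,c)+r$ by at most $K+1$, and $X$ grows at most $f$ times. So we end with (i) or (ii).
\end{proof}

\section{A structure for paths with light missing edges}\label{sec:light}

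Let $\theta_j=\eps2^{-j-1}$ and $\kappa_j=C_ft_j/\theta_j$, where $C_f=2^{\poly(f)}$ is sufficiently large. Define
\[
 \lambda_0=\beta_0=1,\qquad \lambda_{j+1}=\lambda_j+\theta_j,\qquad \beta_{j+1}=\kappa_j^{f+6}\beta_j .
\]
Then $\lambda_j\le\lambda:=1+\eps$, and $\beta_{j+1}\le M_j$ by \eqref{eq:large}. In this section we prove the following.

\begin{lemma}\label{lem:light}
There is a subgraph $H_1\supseteq H_0$ of size $(2/\eps)^{\poly(f)}n$ with the following property. Let $H_1\subseteq H\subseteq G$, $0\le j\le J$ and $W>0$, and let $F$ be a fault set. Let $Q$ be a path from $u$ to $v$ in $G-F$ whose edges outside $H$ have weight at most $W$, and whose vertices $x$ all satisfy $d_F(x,A_j)>\beta_jW$. Then
\[
 d^H_F(u,v)\le\lambda_j\,w(Q)+\beta_jW .
\]
\end{lemma}

\subsection{Construction and size of the structure}

Start with $H_0$. For each $j<J$ and each anchor $(c,X)\in\mathcal C(A_j,A_{j+1})$, let $L(c,X)$ consist of the $\lfloor k_j\rfloor$ vertices of $A_j$ nearest to $c$ in $G-X$, or of all the reachable ones if there are fewer. Run the following procedure, starting with $Y=\emptyset$.
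\begin{quote}
\emph{Store} the shortest paths in $G-Y$ between all pairs of vertices of $L(c,X)$, and let $\Gamma_Y$ be their union. Add to $H_1$ the $\lceil3k_j\kappa_j\beta_j\rceil$ heaviest edges of each stored path. If $|Y|<f$, recurse on $Y\cup\{y\}$ for each vertex $y$ of degree at least $3$ in $\Gamma_Y$.
\end{quote}
Two shortest paths of $G-Y$ that meet intersect in a subpath, and every vertex of degree at least $3$ in $\Gamma_Y$ is an end of such an intersection. So each call makes at most $k_j^4$ recursive calls. Since the depth is at most $f$, the number of added edges obeys \eqref{eq:budget}.

\subsection{Stretch factor of the structure}

Fix $H$ and $F$. For $\xi\ge1$, the \emph{$\xi$-excess} of a path $P$ from $x$ to $y$ is $d^H_F(x,y)-\xi\,w(P)$. It is subadditive under concatenation.

\begin{fact}\label{fact:excess}
Let $P$ be a path in $G-F$ whose edges all have $\xi$-excess at most $\Delta$, where $\Delta\ge0$.
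\begin{itemize}
\item[(a)] If all subpaths of length at most $\gamma$ have $\xi$-excess at most $\Delta$, then $P$ has $\xi$-excess at most $(2w(P)/\gamma+1)\Delta$.
\item[(b)] Consider $h$ vertex sets, such that any two vertices of $P$ in the same set are within distance $\Delta$ in $H-F$. If all subpaths avoiding these sets have $\xi$-excess at most $\Delta$, then $P$ has $\xi$-excess at most $(4h+1)\Delta$.
\end{itemize}
\end{fact}

\begin{proof}
For (a), cut $P$ into $\gamma$-segments. For (b), follow $P$, and on entering one of the sets jump to the last vertex of $P$ in that set. This leaves at most $h$ jumps, $2h$ single edges, and $h+1$ subpaths avoiding the sets.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
We use induction on $j$. The case $j=0$ is vacuous, since $A_0=V(G)$. Assume the statement for $j$, and let $Q$ satisfy the hypotheses for $j+1$. Drop the index $j$ from $t_j,k_j,\theta_j,\kappa_j$, and set
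\[
 r=\beta_jW,\quad \gamma=\kappa r,\quad R=\kappa^2r,\quad R'=\kappa^{f+4}r,\quad \Lambda=\kappa^{f+6}r=\beta_{j+1}W .
\]
Unless stated otherwise, distances are in $G-F$, terminals are of level $j$, and excess means $\lambda_j$-excess.

Every vertex within $4\gamma$ of $Q$ is farther than $\Lambda/2\ge2tR'$ from $A_{j+1}$. By Lemma~\ref{lem:terminals}, it has fewer than $k$ terminals within distance $2R'$, and $H-F$ stretches its distances up to $2R'$ by at most $t$. We use this throughout. For instance, each edge of $Q$ has excess at most $tr$.

\smallskip\noindent
\emph{Step 1. Let $\pi$ be a path stored at level $j$ that avoids $F$, starts within $r$ of $Q$, and has length at most $3\gamma$. Then $\pi$ has excess at most $10tr$.}

The edges of $\pi$ outside $H$ have weight at most $3\gamma/(3k\kappa\beta_j)=W/k$. Fewer than $k$ balls of radius $r/k$ around terminals meet $\pi$. A subpath avoiding these balls has excess at most $r/k$, by the induction hypothesis with $W/k$ in place of $W$. Now apply Fact~\ref{fact:excess}(b) with $\Delta=2tr/k$.

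\smallskip
Let $Z$ be the set of Lemma~\ref{lem:anchors} for $A=A_j$, $S=A_{j+1}$ and $F$.

\smallskip\noindent
\emph{Step 2. Let $Q'$ be a subpath of $Q$ of length at most $R$, with no vertex within $R'$ of $Z$. Then $Q'$ has excess at most $\theta R/2$.}

Call a vertex \emph{covered} if it is within $r$ of a terminal. By induction, a subpath of $Q$ with no covered vertex has excess at most $r$. So we may assume that some terminal $p$ is within $r$ of $Q'$. Apply Lemma~\ref{lem:anchors} to $p$, with radius $3R$ and $K=t$. Alternative (i) is impossible, because $r+3R(t+1)^{f+1}\le R'$. So there is an anchor $(c,X)$ with $X\subseteq F$ and $d_X(c,A_{j+1})>t\ell$, where $\ell=d_F(p,c)+3R$. By Lemma~\ref{lem:terminals}, applied to the fault set $X$, the ball $B_X(c,\ell)$ has fewer than $k$ terminals. It contains every terminal within $r$ of $Q'$. Thus all these terminals belong to $L(c,X)$.

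Follow the recursion of this anchor, adding to $Y$ a failed vertex of degree at least $3$ in $\Gamma_Y$ as long as there is one. We end with $Y\subseteq F$ such that every failed vertex has at most two neighbors in $\Gamma_Y$. Let $Z'$ consist of these neighbors and the endpoints of the failed edges. Then $|Z'|\le2f$.

Let $Q''$ be a subpath of $Q'$ of length at most $\gamma$, with no vertex within $4\gamma$ of $Z'$. We claim that its excess is at most $20tr$. We may assume that it has covered vertices. Let $x$ and $x'$ be the first and the last of them, and let $q$ and $q'$ be terminals within $r$ of $x$ and $x'$. The stored path $\pi$ from $q$ to $q'$ in $G-Y$ has
\[
 w(\pi)\le w(Q[x,x'])+2r\le3\gamma .
\]
It avoids $F$, since otherwise the vertex before its first failed element would be in $Z'$ and within $4\gamma$ of $x$. So Step~1 applies to $\pi$. The parts of $Q''$ before $x$ and after $x'$ each have excess at most $r+tr$. Moving from $x$ to $q$, and from $q'$ to $x'$, costs at most $tr$ each in $H-F$. The excess of $Q''$ is thus at most $2(r+tr)+2tr+10tr+2\lambda_jr\le20tr$, as claimed.

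By Fact~\ref{fact:excess}(a), every subpath of $Q'$ with no vertex within $4\gamma$ of $Z'$ has excess at most $(2\kappa+1)20tr\le60t\gamma$. Apply Fact~\ref{fact:excess}(b) to the balls of radius $4\gamma$ around $Z'$. It bounds the excess of $Q'$ by $(8f+1)60t\gamma\le\theta R/2$.

\smallskip\noindent
\emph{Step 3.} By Step~2 and Fact~\ref{fact:excess}(a), a subpath $P$ of $Q$ with no vertex within $R'$ of $Z$ has excess at most $\theta\,w(P)+R$. In other words, its $\lambda_{j+1}$-excess is at most $R$. Apply Fact~\ref{fact:excess}(b) to the balls of radius $R'$ around $Z$. The $\lambda_{j+1}$-excess of $Q$ is at most $(4|Z|+1)2tR'\le\Lambda$, as required.
\end{proof}

\section{A structure that misses a constant number of edges}\label{sec:centers}

We now augment $H_1$ with the heavy edges of some paths directed towards the source. The goal of this section is the following.

\begin{theorem}\label{thm:missing}
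There is a subgraph $H_2$ of size $(2/\eps)^{\poly(f)}n$ such that, for every fault set $F$ and every vertex $v$ with $d_F(s,v)<\infty$, some walk between $s$ and $v$ in $G-F$ has length at most $(1+9\eps)\,d_F(s,v)$ and makes at most $m^2$ steps along edges outside $H_2$.
\end{theorem}

\subsection{Construction and size of the structure}

A \emph{scale} is a number $D=2^i$ with $i\in\mathbb Z$. Given $D$, put
\[
 r_j=D/M_j^2,\qquad R_j=D/M_j,\qquad \Delta_j=D/\sqrt{M_j}.
\]
By \eqref{eq:large}, we have $t_jR_j\le\Delta_j$, $\beta_{j+1}r_j\le R_j$, $2^{f+1}r_j\le R_j$ and $\sum_j\Delta_j\le2\Delta_0$. The \emph{radii of level $j$} are the numbers $\rho=3^ir_j\le R_j/3$, for integers $i\ge0$. Define the \emph{robust mass} of a vertex $y$ as
\[
 \mu(y,\rho)=\min\bigl\{|B_{F'}(y,\rho)| : F'\text{ is a fault set and }y\notin F'\bigr\}.
\]
Let $u$ be a vertex of a path $\sigma$. At level $j$, the \emph{suspects of $u$ on $\sigma$} are the following vertices, for each of the two directions along $\sigma$ from $u$:
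\begin{itemize}
\item the first $\lceil M_j\rceil$ vertices;
\item for each radius $\rho$ of level $j$ and each integer $a\ge0$ with $2^a\le2N_{j+1}$, the first vertex $y$ with $\mu(y,2\rho)\ge2^a$, if there is one.
\end{itemize}
By \eqref{eq:large}, there are $O(M_j)$ suspects.

Start with $H_2=H_1$. For each $j<J$, each anchor $(c,X_0)\in\mathcal C(A_j^+,\{s\})$ and each scale $D$ with
\begin{equation}\label{eq:scales}
 D/M_j^2<d_{X_0}(c,s)\le2D,
\end{equation}
call \textsc{Explore}$(\emptyset,\emptyset)$, given in Algorithm~\ref{alg:explore}. Its argument $X$ holds elements that are guessed to have failed. Its argument $\Sigma$ holds short segments that are guessed to contain a failure.

\begin{algorithm}[t]
\DontPrintSemicolon
\caption{\textsc{Explore}$(X,\Sigma)$, for a level $j$, a vertex $c$ and a scale $D$}\label{alg:explore}
$U\gets\{s\}\cup\bigcup_{\sigma\in\Sigma}V(\sigma)$\;
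for each $u\in U$, let $\pi_u$ be the shortest $c$--$u$ path in $G-X$ that meets $U$ only in $u$, if any\;
apply Lemma~\ref{lem:exits} in $G$ to the exits $(u,w(\pi_u))$ with $w(\pi_u)\le2D$, with threshold $2D$ and error $r_j$\;
\For{each selected $u$}{
 \emph{store} $\pi_u$, and add its edges of weight greater than $r_j$ to $H_2$\;
 cut $\pi_u$ into $r_j$-segments\;
 \If{$|\Sigma|<f$}{call \textsc{Explore}$(X,\Sigma\cup\{\sigma\})$ for each segment $\sigma$ of $\pi_u$ not in $\Sigma$\;}
 \If{$|X|<f$}{call \textsc{Explore}$(X\cup\{y\},\emptyset)$ for each $y$ that is a cut edge of $\pi_u$, or a suspect of $u$ on a segment of $\Sigma$ containing $u$\;}
}
\end{algorithm}

Each anchor has $O(\log M_j)$ scales. Each call stores $M_j^{\poly(f)}$ paths, adds at most $2M_j^2$ edges of each, and makes $M_j^{\poly(f)}$ recursive calls. The pair $(|X|,|\Sigma|)$ increases lexicographically, so the depth is less than $(f+1)^2$. Hence the number of added edges obeys \eqref{eq:budget}, and $H_2$ has the claimed size.

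\subsection{Where the stored paths stop}

Fix a scale $D$ and a fault set $F$ with $s\notin F$. Write $\phi(v)=d_F(s,v)$. A vertex $u\notin F$ is \emph{$j$-near} if $d^{H_0}_F(u,A_{j+1})\le\Delta_j$. Note that $s$ is always $j$-near. If $u$ is not $j$-near, then Lemma~\ref{lem:terminals} gives
\begin{equation}\label{eq:far}
 |B_F(u,R_j)|<N_{j+1},\qquad d_F(u,A_{j+1})>R_j,\qquad B_F(u,R_j)\subseteq B^{H_0}_F(u,\Delta_j).
\end{equation}
A vertex $u\notin F$ is a \emph{stop of level $j$} for a failed vertex $y$ if it is not $j$-near and:
\begin{itemize}
\item[(S1)] there is a path from $u$ to $y$, called its \emph{leg}, that has length at most $r_j$, no failed element except $y$, and at least $M_j$ vertices besides $y$;
\item[(S2)] $\mu(y,2\rho)<2\,|B_F(u,3\rho)|$ for every radius $\rho$ of level $j$.
\end{itemize}

\begin{lemma}\label{lem:explore}
Suppose that \textsc{Explore} was run for $j$, $c$ and $D$, and that $\phi(c)\le2D$. Then it stored a path $\pi$ from $c$ to a vertex $u$ that avoids $F$ and satisfies $w(\pi)+\phi(u)\le\phi(c)+r_j$. Moreover, $u$ is $j$-near, or is within $r_j$ of an endpoint of a failed edge in $G-F$, or is a stop of level $j$.
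\end{lemma}

\begin{proof}
We descend through the recursion with the following invariant: $X\subseteq F$, and each segment of $\Sigma$ lies in $G-X$ and contains a failed element that is on none of the earlier segments of $\Sigma$.

Consider such a call. The shortest path from $c$ to $s$ in $G-F$, up to its first vertex in $U$, shows that some exit has value at most $\phi(c)$. So some selected $u$ has $w(\pi_u)+\phi(u)\le\phi(c)+r_j$. In particular $u\notin F$.

Suppose that $\pi_u$ contains a failed element. This element is not in $X$. It is on no segment of $\Sigma$, because $\pi_u$ meets $U$ only in $u$. It is either a cut edge of $\pi_u$ or lies on a segment of $\pi_u$. In both cases the corresponding recursive call is made and satisfies the invariant, and we move to it.

Now suppose that $\pi_u$ avoids $F$. If $u$ is $j$-near, we are done. Otherwise $u\ne s$, so $u$ lies on some $\sigma\in\Sigma$. Walk along $\sigma$ from $u$, in a direction that contains a failure, up to the first failed element $y$. If $y$ is an edge, we are done. If $y$ is a suspect, we move to the call $(X\cup\{y\},\emptyset)$.

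In the remaining case, we claim that $u$ is a stop for $y$. Property (S1) holds because $y$ is not among the first $\lceil M_j\rceil$ vertices. For (S2), let $b=|B_F(u,3\rho)|$, and let $2^a$ be the least power of two above $b$. By \eqref{eq:far}, $2^a\le2b\le2N_{j+1}$. Every vertex $y'$ before $y$ on our walk satisfies
\[
 \mu(y',2\rho)\le|B_F(y',2\rho)|\le b<2^a .
\]
Since $y$ is not a suspect, $\mu(y,2\rho)<2^a\le2b$.

The recursion is finite, so the descent ends with the required path.
\end{proof}

The next lemma is the key point. If $y$ had many stops far from each other, their neighborhoods would give $y$ a robust mass too large for (S2). The bound holds for all levels together.

\begin{lemma}\label{lem:stops}
Let $y$ be a failed vertex. Any set of stops for $y$, of arbitrary levels, that are pairwise more than $\Delta_0$ apart in $H_0-F$ has at most $f\cdot2^{O(1/\alpha)}$ members.
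\end{lemma}

\begin{proof}
Fix a level and a leg for each member. By \eqref{eq:far}, a member of level $j$ is farther than $R_j$ from every other member in $G-F$. In particular, the legs are disjoint apart from $y$.

Let $u$ be a member of the least level $j$, and let $i_0=\lceil\alpha^{-1}\log_2(3/\alpha)\rceil$. Then $M_{j+i_0}\ge N_j^3\ge2N_{j+1}$. Suppose that $f+1$ members have level at least $j+i_0$. Every fault set avoiding $y$ misses one of their legs. Hence
\[
 \mu(y,2r_j)\ge2N_{j+1}>2|B_F(u,3r_j)|,
\]
contrary to (S2). So all but $f$ members lie on $i_0$ levels.

Now consider $h>f$ members of one level $j$. Let $b(\rho)$ be the minimum of $|B_F(u,\rho)|$ over these members $u$. For a radius $\rho$ of level $j$, these balls are pairwise disjoint, and each contains its leg apart from $y$. Each ball, together with $y$, spans a subgraph in which all the vertices are within $2\rho$ of $y$. These subgraphs share only $y$, so a fault set avoiding $y$ leaves at least $h-f$ of them intact. With (S2), this gives
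\[
 (h-f)\,b(\rho)\le\mu(y,2\rho)<2\,b(3\rho).
\]
There are $I=\lfloor\log_3M_j\rfloor\ge\frac12\log_3M_j$ radii of level $j$. Multiplying the inequalities and using \eqref{eq:far}, we get
\[
 \Bigl(\frac{h-f}2\Bigr)^{I}\le b(3^Ir_j)<N_{j+1}\le M_j^{2/\alpha}.
\]
Therefore $h\le f+2\cdot3^{4/\alpha}$.
\end{proof}

The \emph{centers} for $F$ and $D$ are the following vertices:
\begin{itemize}
\item the source $s$ and the endpoints of the failed edges;
\item the set $Z$ of Lemma~\ref{lem:anchors} for $S=\{s\}$, $F$ and the chain $A_0^+\supseteq A_1^+\supseteq\cdots$;
\item for each failed vertex, a maximal set of its stops that are pairwise more than $\Delta_0$ apart in $H_0-F$.
\end{itemize}
Every stop is within $\Delta_0$ of a center in $H_0-F$. By Lemmas~\ref{lem:anchors} and~\ref{lem:stops}, the number of centers is bounded by an integer $2^{\poly(f)}$ that depends only on $f$ and $\alpha$. This integer is our parameter $m$. Put $\eta=\eps/m^2$.

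\subsection{Stretch factor of the structure}

Define the loss of a move from $u$ to $u'$ as
\[
 \loss(u,u')=d^{H_2}_F(u,u')-\lambda\,\bigl(\phi(u)-\phi(u')\bigr).
\]
It satisfies the triangle inequality, and it is at most $3d^{H_2}_F(u,u')$. Also, if $\loss(u,u')\le a$ with $a\ge0$, then $\phi(u')\le\phi(u)+a$.

\begin{lemma}\label{lem:flow}
Every vertex $v$ with $\phi(v)\le D$ has a center $z(v)$ with $\loss(v,z(v))\le\eta D$.
\end{lemma}

\begin{proof}
We start at $v\in A_0$. We show that from the current vertex $p\in A_j$ we can move either to $A_{j+1}$ with loss at most $10\Delta_j$, or to a center with loss at most $7\Delta_j+3\Delta_0$. Since $A_J=\{s\}$, we end at a center. The total loss is at all times at most $23\Delta_0\le\eta D$, by \eqref{eq:large}. In particular, every vertex that we move to has $\phi\le2D$.

If $p$ is $j$-near, move to $A_{j+1}$ with loss at most $3\Delta_j$. Otherwise apply Lemma~\ref{lem:anchors} with $A=A_j^+$, $S=\{s\}$, $r=r_j$ and $K=1$. Either alternative gives a vertex within $R_j$ of $p$ in $G-F$. By \eqref{eq:far}, we reach it with loss at most $3\Delta_j$. In case (i) it is a center. In case (ii) it is the vertex $c$ of an anchor $(c,X_0)$, with $r_j<d_{X_0}(c,s)\le\phi(c)\le2D$. So \eqref{eq:scales} holds, and Lemma~\ref{lem:explore} gives a path $\pi$ from $c$ to some $u$.

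Let $x$ be the first $j$-near vertex of $\pi$, or $x=u$ if there is none. The edges of $\pi$ outside $H_2$ have weight at most $r_j$. By \eqref{eq:far}, the vertices before $x$ are farther than $R_j\ge\beta_{j+1}r_j$ from $A_{j+1}$. So Lemma~\ref{lem:light}, with level $j+1$ and $W=r_j$, applies to the part of $\pi$ before $x$. The edge entering $x$ is either in $H_2$, or has its ends within $\Delta_j$ in $H_0-F$, again by \eqref{eq:far}. Therefore
\[
 d^{H_2}_F(c,x)\le\lambda\,w(\pi[c,x])+R_j+\Delta_j .
\]
Since $\phi(x)\le\phi(u)+w(\pi[x,u])$, we also have $w(\pi[c,x])\le\phi(c)-\phi(x)+r_j$. Thus $\loss(c,x)\le4\Delta_j$.

If $x$ is $j$-near, move on to $A_{j+1}$ with loss at most $3\Delta_j$. Otherwise $x=u$ is a stop, or is within $r_j$ of an endpoint of a failed edge. In both cases it is within $\Delta_0$ of a center in $H_0-F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:missing}]
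Let $v\ne s$, and choose the scale $D$ with $2\phi(v)\le D<4\phi(v)$. Take $z(s)=s$. We first move in $H_2-F$ from $v$ to the center $z_1=z(v)$, which has $\phi(z_1)\le D$.

Suppose that we are at a center $z_i\ne s$ with $\phi(z_i)\le D$. Let $Q$ be the shortest path from $z_i$ to $s$ in $G-F$. Let $x$ be the first vertex of $Q$ with $\phi(z(x))<\phi(z_i)$; it exists because $s$ qualifies. Every earlier vertex $u$ has $\phi(u)\le\phi(z_i)\le\phi(z(u))$. So Lemma~\ref{lem:flow} gives $d^{H_2}_F(u,z(u))\le\eta D$.

We travel from $z_i$ to $x$ as follows. From the current vertex $u$, go in $H_2-F$ through $z(u)$ to the last vertex $u'$ before $x$ on $Q$ with $z(u')=z(u)$. Then take the next edge of $Q$, and repeat. Each center is used at most once. So we use at most $m$ edges outside $H_2$, and the length is at most $\phi(z_i)-\phi(x)+2m\eta D$. From $x$, move in $H_2-F$ to $z_{i+1}=z(x)$. The whole round has length at most
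\[
 \lambda\bigl(\phi(z_i)-\phi(z_{i+1})\bigr)+(2m+1)\eta D .
\]
Since $\phi(z_i)$ strictly decreases, we reach $s$ within $m-1$ rounds. The walk makes at most $m^2$ steps outside $H_2$, and its length is at most $\lambda\phi(v)+2m^2\eta D\le(1+9\eps)\phi(v)$.
\end{proof}

\section{An $(f,1+\eps)$-\ASPT{} structure}\label{sec:final}

It remains to remove the missing edges. Applying Lemma~\ref{lem:exits} to the edges entering each vertex would remove one missing edge, but would cost $\Theta(n)$ edges \emph{per scale}. We apply it instead to groups of vertices, with only a linear number of groups over all the scales.

\begin{lemma}\label{lem:one}
For every spanning subgraph $H$ of $G$ and every $0<\delta\le1$, one can add $(2/\delta)^{\poly(f)}n$ edges to $H$ to obtain a subgraph $H'$ such that, for every fault set $F$ and every edge $(x',x)$ of $G-F$,
\[
 d^{H'}_F(s,x)\le(1+\delta)\bigl(d^H_F(s,x')+w(x',x)\bigr).
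\]
\end{lemma}

\begin{proof}
Partition the vertices uniformly at random into classes $V_1,\dots,V_{2f+1}$. A \emph{$V_i$-detour} of an edge $e$ is a path between the ends of $e$ whose edges are all lighter than $e$ and whose internal vertices all lie in $V_i$. Let $\Phi_i$ be the set of edges with no $V_i$-detour. By induction on the weight, every other edge has a $V_i$-detour contained in $\Phi_i$.

The edges of $\Phi_i$ with both ends in $V_i$ form a forest $T_i$. Whether $e\in\Phi_i$ does not depend on the classes of the ends of $e$. Hence $\mathbb E|\Phi_i|\le(2f+1)^2n$. Fix a partition with $\sum_i|\Phi_i|=O(f^3n)$, and add all the sets $\Phi_i$ to $H'$.

For each class $i$ and each scale $D$, put $\rho=\delta D/14$ and define \emph{portals} of two kinds.
\begin{itemize}
\item The endpoints of the edges of $\Phi_i$ with weight in $(\rho,D]$ are portals.
\item Call a vertex \emph{eligible} if it starts a path in $T_i$ of length at least $\rho$ whose edges have weight at most $\rho$. Take as portals a maximal set of eligible vertices that are pairwise more than $2\rho$ apart in $T_i$.
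\end{itemize}
Regard edges as continuous intervals. For the portals of the second kind, the initial portions of length $\rho$ of their paths are disjoint. So there are at most $\sum_{e\in T_i,\,w(e)\le\rho}w(e)/\rho$ of them, and this quantity sums to at most $2|T_i|$ over the scales. The total number of portals, over all classes and scales, is therefore $O(f^3n\log(2/\delta))$.

The \emph{bag} of a portal $q$ is the set of vertices $x$ joined to $q$ by a path in $\Phi_i$ of length at most $3\rho$ whose vertices, except possibly $x$, lie in $V_i$. For each bag, form an exit $(y',w(y',y))$ for each vertex $y$ of the bag and each edge $(y',y)$ of $G$. We call $y$ the \emph{head} of this exit. Apply Lemma~\ref{lem:exits} in $H$, with threshold $D$ and error $\rho$, and add the edges of the selected exits to $H'$. Then branch on each element that is the head or the edge of a selected exit: delete the exits having that head or that edge, and repeat the selection, down to depth $f$. This adds $(2/\delta)^{\poly(f)}$ edges per bag, which proves the size bound.

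Now fix $F$ and an edge $e=(x',x)$ of $G-F$, and suppose that $\ell=d^H_F(s,x')+w(e)$ is finite. Choose $D$ with $D/2<\ell\le D$. Choose a class $V_i$ that contains no failed vertex and no endpoint of a failed edge. If $e\in\Phi_i$, we are done. Otherwise let $P\subseteq\Phi_i$ be a $V_i$-detour of $e$, directed from $x$ to $x'$. Each of its edges has an end in $V_i$, so $P$ avoids $F$. If $w(P)\le3\rho$, we are again done.

Assume that $w(P)>3\rho$. We claim that $x$ lies in a bag for $i$ and $D$. If some edge of $P$ that starts at distance less than $2\rho$ from $x$ along $P$ is heavier than $\rho$, then its first endpoint is a portal whose bag contains $x$. Otherwise, the first vertex at distance at least $2\rho$ along $P$ is at distance less than $3\rho$, and so is not $x'$. Then the second vertex of $P$ is eligible. It is within $2\rho$ of a portal in $T_i$, and $x$ is in the bag of that portal.

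By the choice of $i$, any two surviving vertices of this bag are within $6\rho$ of each other in $H'-F$. Follow the branching of the bag, deleting only failed elements. The exit of $e$ is never deleted, so at each step some selected exit has value at most $\ell+\rho$. If its head or its edge has failed, branch on that element. After at most $f$ branchings, we find such an exit whose head and edge both survive. Hence
\[
 d^{H'}_F(s,x)\le\ell+\rho+6\rho=\ell+\delta D/2\le(1+\delta)\ell. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H^{(0)}=H_2$. For $1\le i\le m^2$, obtain $H^{(i)}$ from $H^{(i-1)}$ by Lemma~\ref{lem:one} with $\delta=\eps/m^2$. Since $m=2^{\poly(f)}$, the final graph $H$ has size $(2/\eps)^{\poly(f)}n$.

Given $F$ and $v$, take the walk of Theorem~\ref{thm:missing}, directed away from $s$. Let $x_i$ be the vertex reached by its $i$-th step outside $H_2$, and let $\ell_i$ be the length of the walk up to that point. By induction, Lemma~\ref{lem:one} gives $d^{H^{(i)}}_F(s,x_i)\le(1+\delta)^i\ell_i$. Therefore
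\[
 d^H_F(s,v)\le(1+\delta)^{m^2}(1+9\eps)\,d_F(s,v)=(1+O(\eps))\,d_F(s,v).
\]

For fixed $f$ there are polynomially many fault sets. So the greedy test of Lemma~\ref{lem:base}, the covering test of Lemma~\ref{lem:exits} and the robust masses can all be computed by enumeration. Only polynomially many scales have an anchor or a portal. Each random choice can be checked, and succeeds with at least inverse polynomial probability by Markov's inequality. Repeating each choice until it succeeds gives expected polynomial time.
\end{proof}

\section{Relation with spanners, and a lower bound}\label{sec:spanners}

Taking a union over several sources gives a \emph{sourcewise} spanner.

\begin{corollary}
For fixed $f$ and $\eps$, and any $S\subseteq V(G)$, there is a subgraph of size $O(|S|\,n)$ that preserves all distances from $S$ within a factor of $1+\eps$ after any $f$ vertex and edge failures.
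\end{corollary}

For $|S|\le n/2$ this is optimal for every stretch below $3$, even without failures, as the complete bipartite graph between $S$ and the other vertices shows.

The first stage alone gives an all-pairs guarantee. It is a fault-tolerant counterpart of the weighted near-additive spanners of \cite{EGN19}.

\begin{corollary}
For fixed $f$ and $\eps$, every positively weighted undirected graph $G$ has a subgraph $H$ of size $O(n)$ such that, for every fault set $F$ and all vertices $u,v$ that are connected in $G-F$,
\[
 d_{H-F}(u,v)\le(1+\eps)\,d_{G-F}(u,v)+(\log n)^{O(\log\log n)}\,W,
\]
where $W$ is the largest edge weight on a shortest path from $u$ to $v$ in $G-F$.
\end{corollary}

\begin{proof}
Add an isolated vertex as the source, and apply Lemma~\ref{lem:light} with $j=J$. Every other vertex is at infinite distance from $A_J$. Finally, $J=O(\log\log n)$ and each $\kappa_j$ is polylogarithmic in $n$, so $\beta_J=(\log n)^{O(\log\log n)}$.
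\end{proof}

The exponential dependence on $f$ follows from a known binary-tree gadget (compare \cite{BCR16,BGLP16}). We include the argument for completeness.

\begin{fact}
If $n\ge2^{f+2}$ and $\sigma<3$, there is an $n$-vertex graph in which every $(f,\sigma)$-\ASPT{} has at least $2^{f-1}n$ edges.
\end{fact}

\begin{proof}
Take a complete binary tree of depth $f$, rooted at $s$, with edges of weight $0$. Join each leaf to each of the remaining vertices, of which there are at least $n/2$, by an edge of weight $1$. Given a leaf $x$, fail the $f$ siblings of the non-root vertices on the path from $s$ to $x$. Each vertex $v$ outside the tree is then at distance $1$ from $s$. Without the edge $(x,v)$, its distance would be at least $3$.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

In undirected graphs, almost shortest paths from a source can be protected against any fixed number of vertex and edge failures with a constant number of edges per vertex, whatever the weights.

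Three questions remain. The first is the exact constant: we made no attempt to optimize the polynomial in the exponent, and the true size may be $(2/\eps)^{O(f)}n$. The second is the running time, since our construction enumerates fault sets. The third is whether the structure has an equally compact oracle. Storing it gives linear space, but a query then requires a shortest-path computation. We do not know whether linear space and constant query time can be achieved together for multiple vertex failures.

\end{document}
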